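\documentclass[twoside,10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\A{\mathbb A}
\def\K{\mathcal K}
\def\U{\mathcal U}
\def\F{\mathcal F}
\def\J{\mathcal J}
\def\OO{\mathcal O}
\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\rr{\mathfrak r}
\def\la{\langle}
\def\ra{\rangle}
\def\spec#1{\mathrm{Spec}(#1)}

\begin{document}

\title[Unimodular rows and homology stability]{Unimodular rows and the first obstruction to homology stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a commutative noetherian ring of dimension $d\geq 2$ with many units, for instance an algebra over an infinite field. For smooth algebras, Fasel identified the orbit group $Um_{d+1}(A)/E_{d+1}(A)$ with $H^d(A,K^{MW}_{d+1})$. We extend this theorem from degree one to all degrees, with no smoothness assumption: for every $j\geq 2$, the relative homology group $H_j(SL_{d+j}(A),SL_{d+j-1}(A))$ is isomorphic to $H^d(A,K^{MW}_{d+j})$. This group is the first obstruction to homology stability. We deduce exact sequences for the unstable Quillen $K$-groups at the edge of the stable range. The isomorphism fails in general for $d=1$, and also over the field with two elements.
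\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $A$ be a commutative noetherian ring of dimension $d$. Stability theorems say that, in a given degree, nothing changes between ranks $n-1$ and $n$ once $n$ is large compared with $d$. One would like to know what happens at the first rank where they cease to apply.

For unimodular rows, this is the length $d+1$. The orbit set $Um_{d+1}(A)/E_{d+1}(A)$ is an abelian group if $d\geq 2$, by van der Kallen (\cite{vdK83}). Building on work of Morel (\cite{Mo}), Fasel obtained an isomorphism
$$Um_{d+1}(A)/E_{d+1}(A)\simeq H^d(A,K^{MW}_{d+1})$$
for $A$ smooth of dimension $d\geq 3$ over a perfect field of characteristic not $2$ (\cite[Theorem 4.9]{Fa}). For smooth algebras, orbits of rows of any length $\geq 3$ are now known to be motivic homotopy classes (\cite{AHW2}), and Lerbet compared the group laws in van der Kallen's range (\cite{Le}). These results belong to degree one, the degree of $K_1$.

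In higher degrees, the orbit set is replaced by the homology of the pair $(SL_n(A),SL_{n-1}(A))$. Following \cite{NS}, a ring has \emph{many units} if it contains arbitrarily long finite sequences all of whose nonempty partial sums are units. Any algebra over an infinite field, or over a local ring with infinite residue field, is an example. For such rings, Schlichting proved that $H_i(SL_n(A),SL_{n-1}(A))=0$ for $i<n-d$, together with the corresponding conjecture of Bass on unstable $K$-groups (\cite{Sch}). For a local ring with infinite residue field, he showed that the first obstruction lies in degree $n$ and is $K_n^{MW}(A)$. This extends theorems of Nesterenko and Suslin (\cite{NS}) and of Hutchinson and Tao (\cite{HT}). To our knowledge, there was no general description of the group in degree $n-d\geq 2$ when $d>0$. Our main result provides one (Theorem \ref{main} below).

\begin{thm*}
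Let $A$ be a commutative noetherian ring with many units, of dimension $d\geq 2$. For every $j\geq 2$ there is a natural isomorphism
$$\phi:H_j(SL_{d+j}(A),SL_{d+j-1}(A);\Z)\longrightarrow H^d_{Zar}(\spec A,\K^{MW}_{d+j}).$$
\end{thm*}

The ring may be singular or non reduced, and it need not contain a field. Let $K_i(r,A)=\pi_iBGL_r(A)^+$ be the unstable Quillen $K$-groups. Fasel's theorem computes the obstruction in the stabilization sequence for $SL_r(A)/E_r(A)$, and we obtain the higher form of that sequence (Theorem \ref{unstable}).

\begin{thm*}
For $A$ as above, $j\geq 3$ and $n=d+j$, there is an exact sequence
$$K_j(n-1,A)\to K_j(n,A)\to H^d(A,\K_n^{MW})\to K_{j-1}(n-1,A)\to K_{j-1}(A)\to 0.$$
\end{thm*}

For $j=2$ we only obtain the corresponding sequence in homology. In Section \ref{examples} we show that Schlichting's range is sharp for all $d,j\geq 2$, and that it improves by one for smooth algebras over $\overline{\mathbb F}_p$. We also give counterexamples to the main theorem for a smooth affine curve and for $\mathbb F_2[x,y]$, so that neither of its two hypotheses can be omitted.

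The proof does not use $\A^1$-homotopy theory. We compute the relative homology with the poset of affine summands of $A^n$ that miss the origin, a poset studied over finite fields by Lusztig (\cite{Lu}). Its cycles behave like boundaries of polytopes, and $\phi$ is a winding number (Section \ref{homom}). In Section \ref{generators} we show that boxes parallel to the coordinate axes generate. The first half of that argument adapts the dilation method of Hadwiger and Sah from scissors congruence (\cite{Sah}). In Section \ref{inverse} we cut a box into contributions of closed points. When all sides but one are fixed, the class of a box becomes a function of a relative unimodular row. The degree one theorem, applied to a singular double of $A$, then yields the inverse of $\phi$. We therefore also prove the degree one theorem for singular rings.

\subsection{Conventions}
Rings are commutative. Unless stated otherwise, $A$ is noetherian with many units, $X=\spec A$, $d=\dim A\geq 2$ and $n=d+j$ with $j\geq 1$. We write $X_s=\spec{A_s}$. Homology is integral and cohomology is Zariski. For a sheaf $\mathcal G$ and an open set $U$, we denote by $\mathcal G_U$ the extension by zero of $\mathcal G|_U$. The functor $H^d(X,-)$ is right exact and commutes with direct sums.

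A subset of a scheme has \emph{height $\geq c$} if all its points do. A row $a\in A^d$ is \emph{good} if $V(a)$ has height $\geq d$. In that case $V(a)$ is a finite set of closed points.

Let $\tilde E_r(A)$ be the kernel of $GL_r(A)\to K_1(A)$. By \cite{Ba,Va}, the map $SL_{d+1}(A)\to SK_1(A)$ is onto, and for $r\geq d+2$ the group $E_r(A)$ equals $\tilde E_r(A)$ and is transitive on $Um_r(A)$.

\section{Symbols in the top cohomology group}

\subsection{General position}
Partial sums provide arbitrarily large finite sets $\Omega\subset A^\times$ whose pairwise differences are units. Such a set injects into every residue field.

\begin{lem}\label{gp}
Let $B$ be a noetherian ring with many units.
\begin{enumerate}[(i)]
\item Let $\p_1,\ldots,\p_r$ be primes not containing an ideal $I$. Every coset of $I$ has an element whose residue at each $\p_i$ avoids a prescribed finite set.
\item Let $Z_1,\ldots,Z_r\subset\A^N_B$ be constructible, with $Z_i$ of height $\geq c_i$. There is a section $t\in(B^\times)^N$ such that each $t^{-1}(Z_i)$ has height $\geq c_i$.
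\end{enumerate}
\end{lem}

\begin{proof}
For (i), take $g\in I$ outside all the $\p_i$ and add $\omega g$ for a suitable $\omega\in\Omega$. For (ii), replace the $Z_i$ by their closures and choose $t_N\in\Omega$ such that $T_N-t_N$ vanishes at none of their generic points. A point of $Z_i$ on $T_N=t_N$ has height $\geq c_i+1$ in $\A^N_B$, hence height $\geq c_i$ in that hyperplane. Conclude by induction.
\end{proof}

We refer to such choices as \emph{general}. The height of a point of $\A^N_B$ is the height of its image plus its height in the fibre, so the hypothesis of (ii) is checked by linear algebra over the residue fields.

\subsection{The sheaf $K^{MW}$}
For a ring $R$, let $K^{MW}_*(R)$ be the graded ring generated by $\eta$ and the $[u]$, $u\in R^\times$, subject to the Hopkins--Morel relations (\cite[Definition 3.1]{Mo}). Let $\K_r=\K_r^{MW}$ be the associated Zariski sheaves. The elements $\la u\ra=1+\eta[u]$ and $\epsilon=-\la-1\ra$ are central.

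Let $R$ be local with infinite residue field. We use the following results of \cite[\S4]{Sch}. One has
$$[uv]=[u]+\la u\ra[v],\qquad [u][-u]=0,\qquad [u][v]=\epsilon[v][u],\qquad \la u^2\ra=1.$$
For $r\geq 1$, the group $K_r^{MW}(R)$ is generated by the \emph{symbols} $[u_1]\cdots[u_r]$. For $r\geq 2$, it is the degree $r$ part of the tensor algebra over $\Z[R^\times]$ of the augmentation ideal $\tilde\Z[R^\times]$, modulo the Steinberg relations. Thus for $r\geq 3$ the following relations, in any place or any two adjacent places, give a presentation of this abelian group:
\begin{equation}\label{pres}
[1]=0,\qquad ([bu]-[b])[v]=[u]([bv]-[b]),\qquad [t][1-t]=0.
\end{equation}
Since $[x]-[\alpha]=\la\alpha\ra[x/\alpha]$, we also have
\begin{equation}\label{line}
([x]-[\alpha])([y]-[\beta])=0\quad\text{if } x/\alpha+y/\beta=1.
\end{equation}
The next lemma is a form of an identity used in \cite{NS,HT,Sch}.

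\begin{lem}\label{fractions}
If $b_1,\ldots,b_r\in R$ and their pairwise differences are units, then
$$[b_1]\cdots[b_r]=\sum_{i=1}^r[b_1-b_i]\cdots[b_{i-1}-b_i]\,[b_i]\,[b_{i+1}-b_i]\cdots[b_r-b_i].$$
\end{lem}

\begin{proof}
For $r=2$, expand \eqref{line} with $x=b_1$, $y=b_2$ and $\alpha=-\beta=b_1-b_2$. In general, multiply the formula for $r-1$ by $[b_r]$ and apply the case $r=2$ to the factors $[b_i]$ and $[b_r]$ of the $i$-th term. This gives the first $r-1$ required terms. The remaining terms add up to the last one, by the formula for the $r-1$ units $b_i-b_r$.
\end{proof}

The following is a version of the symbols of Dennis and Stein (\cite{DS}).

\begin{lem}\label{ds}
Let $u_1,\ldots,u_r\in R$, $\pi=u_1\cdots u_r$ and $g\in\pi R$, with $1-g\in R^\times$. The section $[1-g][u_1]\cdots[u_r]$ of $\K_{r+1}$ over $\spec{R_\pi}$ extends to $\spec R$.
\end{lem}

\begin{proof}
We use induction on $r$ and may assume that $\pi$ is not a unit. Write $g=\pi b$. If $b$ is not a unit, then $b'=1+b-\pi b$ is one and $1-g=(1-\pi b')/(1-\pi)$. So we may assume $b\in R^\times$. Let $\omega=[1-g][u_1]\cdots[u_{r-1}]$. At any point of $\spec{R_\pi}$, the units $x$ with $\omega[x]=0$ form a group containing $g,-u_1,\ldots,-u_{r-1}$. Hence $\omega[u_r]=\omega[(-1)^{r-1}/b]$, and $\omega$ extends by induction.
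\end{proof}

\subsection{Local symbols}
Let $Y$ be a noetherian scheme over a ring with many units. For a function $a$ on $Y$, let $\delta(a)\in H^1_{V(a)}(Y,\K_1)$ be the boundary of $[a]$. For a row, put $\delta(a_1,\ldots,a_r)=\delta(a_1)\cdots\delta(a_r)$. If $x$ has height $r$ and $a$ is a system of parameters of $\OO_x$, we get a class $\delta_x(a)\in H^r_x(\K_r)$. We call $\delta_x(a)[u_1]\cdots[u_j]$, where $u_i\in\OO_x^\times$, a \emph{local symbol}. If $x$ is closed, we use the same notation for its image in $H^r(Y,\K_{r+j})$.

\begin{lem}\label{delta}
The class $\delta_x(a)[u]$ depends on $u$ only modulo $(a)$, and $\delta_x(ag)=\la\det g\ra\delta_x(a)$ for $g\in GL_r(\OO_x)$. In particular, $\delta_x(a)$ depends on $a$ only modulo $(a)^2$.
\end{lem}

\begin{proof}
Any element of $1+(a)$ is a product of elements $1-a_ib_i$, and $\delta(a_i)[1-a_ib_i]=0$ by Lemma \ref{ds}. This gives the first assertion. For diagonal $g$, the second follows from $[ua_i]=[u]+\la u\ra[a_i]$. The identity
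$$[a_1][a_2]=[a_1][a_2-a_1]+[a_1-a_2][a_2]$$
of Lemma \ref{fractions} is the \v Cech cocycle condition for the three open sets where $a_1$, $a_2$ or $a_2-a_1$ is invertible. Any two of them have the same union, so $\delta(a_1,a_2)=\delta(a_1,a_2-a_1)=\delta(a_1-a_2,a_2)$. These operations on adjacent entries and the diagonal matrices generate $GL_r(\OO_x)$.
\end{proof}

\subsection{An approximation result}
The induction below follows the one of Kato and Saito for Milnor $K$-theory (\cite[\S2]{KS}). For $e=0$, read $\Z$ in place of $\K_e$.

\begin{prop}\label{approx}
Let $Y$ be as above, quasi-affine and of dimension $\leq e$. Let $U\subset Y$ be open, and let $\beta=(\beta_\nu)$ be a finite family of symbols with entries in $\OO(U)^\times$. For every $\xi\in H^e(Y,(\K_e)_U)$ there is an integral combination $\xi'$ of classes $\delta_x(a)$, with $x\in U$ of height $e$, such that $\xi\beta_\nu=\xi'\beta_\nu$ in $H^e(Y,\K_*)$ for all $\nu$.
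\end{prop}

\begin{proof}
The case $e=0$ is clear. Let $e\geq 1$. For $y$ of height $e$, let $Y_y^\circ$ be the punctured spectrum of $\OO_y$. By the coniveau spectral sequence, $H^e(Y,\mathcal G)$ is generated, for any sheaf $\mathcal G$, by the images of the maps
$$\partial_y:H^{e-1}(Y_y^\circ,\mathcal G)\to H^e_y(\mathcal G)\to H^e(Y,\mathcal G).$$
The sheaf $(\K_e)_U$ is generated by the subsheaves $(\K_{e-1})_{U'}[f]$, where $U'\subset U$ and $f\in\OO(U')^\times$. Apply the induction hypothesis on $Y_y^\circ$ to the family $[f]\beta$. It remains to treat the families
$$r_y(f)=\partial_y(\delta_c(a)[f]\beta),$$
where $c\in U$ has height $e-1$, the point $y\neq c$ lies on the curve $C=\overline{\{c\}}$, and $f$ is a unit of $O=\OO_c/(a)$. Fix $c$ and $a$. We have $\sum_yr_y(f)=0$ for every $f$.

We claim that for each $y$ there is $t\in\OO_y$, invertible at $c$, such that $r_y(1+g)=0$ for all $g\in t\m_y$. Put $R=\OO_y$ and let $\q\subset R$ be the preimage of $(a)^2\OO_c$. Clearing denominators with squares, we may assume that $a$ and the entries of $\beta$ lie in $R$. By Lemma \ref{delta}, we may add elements of $\q$ to all of these. So we may first arrange that the product $s$ of the entries of $\beta$ lies in no minimal prime. Then we take $a$ general, so that $V(a)\cap Y_y^\circ$ consists of $c$ and finitely many other points $c_i$ of height $e-1$, at which $s$ is invertible. Choose $t\in sR$ invertible at $c$ and lying in every $(a)\OO_{c_i}$. For $g\in t\m_y$, Lemma \ref{ds} extends $[1+g]\beta_\nu$ to a section $\gamma$ over $\spec R$. The class $\delta(a)\gamma$ is defined on $\spec R$, so $\partial_y$ kills its restriction. Its components at the $c_i$ vanish by Lemma \ref{delta}. This proves the claim.

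Applying the claim also to $[f]\beta$, we get $r_y(f(1+g))=r_y(f)$ for $g$ in an ideal of the same form.

Now fix $y$ and $f$. Choose a finite set $T\ni y$ of closed points of $C$ such that, near every other point of $C$, we are inside $U$, the $a_i$ are regular and $V(a)=C$. The image in $O$ of the semilocal ring of $T$ has dimension one and total ring of fractions $O$. Apply the Chinese remainder theorem to a numerator and a denominator of $f$. We find $f'\in O^\times$ with $r_y(f')=r_y(f)$ and $r_{y'}(f')=0$ for the other $y'\in T$. Therefore $r_y(f)=-\sum_{z\notin T}r_z(f')$. At $z\notin T$, write $f'=f_1/f_2^2$ with $f_i\in\OO_z$. Then $r_z(f')=\pm(\delta_z(a,f_1)-\delta_z(a,f_2^2))\beta$, where a term is zero if $f_i$ is a unit. This has the required form.
\end{proof}

By right exactness of $H^d$, we get:

\begin{cor}\label{gen}
The group $H^d(X,\K_n)$ is generated by the local symbols at points of height $d$.
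\end{cor}

\section{The homomorphism to $H^d(X,K_n^{MW})$}\label{homom}

\subsection{Flats and polytopes}
A \emph{flat} is a coset $L=v+D$, where the direction $D$ is a free direct summand of $A^n$. Its rank is that of $D$. Let $Z(L)\subset X$ be the zero locus of the image of $v$ in $A^n/D$. We call $L$ \emph{admissible} if $Z(L)=\emptyset$. A flat of rank $j$ is \emph{good} if $Z(L)$ has height $\geq d$. Let $\U=\U_n(A)$ be the poset of admissible flats, and let $\tilde C(\U)$ be the augmented chain complex of its nerve. The elements of rank zero are the unimodular rows.

A \emph{frame} is an ordered basis of a direct summand of $A^n$. Frames form a semi-simplicial set $W$, as in \cite{vdK80}. Barycentric subdivision and passage to affine spans give a $GL_n(A)$-equivariant chain map $\iota:\tilde C(W)\to\tilde C(\U)$.

Let $K$ be an oriented real convex polytope of dimension $j$. A \emph{labelling} is an order preserving map from its nonempty proper faces to $\U$. The barycentric subdivision of $\partial K$ then gives a class in $\tilde H_{j-1}(\U)$. We use three rules. The first and the third hold because the flats inside a given admissible flat form a cone.
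\begin{enumerate}[(a)]
\item If all labels lie in one admissible flat, the class is zero.
\item If the faces of dimension $<j$ of a $(j+1)$-polytope are labelled, the classes of its oriented facets add up to zero.
\item Suppose that $K$ is subdivided and that the cells of dimension $<j$ are labelled, the label of a cell in a proper face of $K$ being contained in the label of that face. Then the class of $K$ is the sum of the classes of the $j$-cells.
\end{enumerate}

Let $L=v+D$ have rank $j$. Choose a basis of $D$, cut it into blocks of lengths $m_1,\ldots,m_q$, and choose \emph{sizes} $c_1,\ldots,c_q\in A$. Consider the product of the real simplices $\{1\geq t_1\geq\cdots\geq t_{m_i}\geq 0\}$. A face is cut out by some of the equations $t_1=1$, $t_l=t_{l+1}$ and $t_{m_i}=0$. We label it by the flat in $L$ with the same equations, where the origin is $v$ and $1$ is replaced by $c_i$. If the labels of the facets are admissible, we call this a \emph{prism} in $L$.

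A \emph{box} is a prism whose blocks all have length one. Choose a decomposition $A^n=P\oplus D=P\oplus A^j$, and write $v=(a,u_1',\ldots,u_j')$ and $u_l=u_l'+c_l$. We denote the class of the box by
$$[a\,|\,(u_1',u_1),\ldots,(u_j',u_j)].$$
The pairs are its \emph{sides} and their entries are its \emph{endpoints}. Admissibility means that all endpoints are units modulo the ideal $(a)=\{\xi(a):\xi\in P^*\}$. We abbreviate a side $(1,u)$ to $u$. The box is \emph{standard} if the decomposition is the standard one $A^d\oplus A^j$.

\subsection{The winding number}

\begin{prop}\label{winding}
Let $R$ be a local ring with infinite residue field and let $n\geq 1$. Then $\tilde H_i(\U_n(R))=0$ for $i\neq n-1$. There is a natural homomorphism
$$\theta:\tilde H_{n-1}(\U_n(R))\to K_n^{MW}(R)$$
with $\theta(gz)=\la\det g\ra\theta(z)$ for $g\in GL_n(R)$. Up to a sign depending only on $n$, it sends the box in $R^n$ with sides $(u_i',u_i)$ to $\prod_i([u_i]-[u_i'])$.
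\end{prop}

\begin{proof}
The poset has dimension $n-1$. Let $W(L)\subset W$ consist of the frames contained in the admissible flat $L$. Coning with a general point shows that $\tilde H_p(W)=0$ for $p\leq n-2$ and $\tilde H_p(W(L))=0$ for $p<\mathrm{rk}\,L$. So we can construct inductively a chain map $\rho:\tilde C(\U)\to\tilde C(W)$ sending $L_0<\cdots<L_p$ into $W(L_p)$. Both $\iota\rho$ and the identity are carried by the cones $\U_{\leq L_p}$, so they are homotopic. This proves the vanishing.

Let $z$ be an $(n-1)$-cycle. It is a combination of flags $L_0<\cdots<L_{n-1}$ with $\mathrm{rk}\,L_i=i$. Call linear coordinates $x=(x_1,\ldots,x_n)$ general for $z$ if, for each $L_{i-1}$ occurring in $z$, any $i-1$ of them are coordinates on its direction and any $i$ of them are coordinates on its linear span. This is a nonempty open condition over the residue field. The flat $L_{i-1}$ then has a unique point with $x_1=\cdots=x_{i-1}=0$, and the value $h(L_{i-1})$ of $x_i$ there is a unit. Define $\theta_x(z)$ by sending each flag to $[h(L_0)]\cdots[h(L_{n-1})]$.

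We show that $\theta(z)=\la\det x\ra^{-1}\theta_x(z)$ is independent of $x$. Since $z$ is a cycle, any function of flags that ignores one member sums to zero on $z$. Replacing $x_n$ by $\lambda x_n+\sum_{i<n}c_ix_i$ only changes $[h(L_{n-1})]$, into $[\lambda]+\la\lambda\ra[h(L_{n-1})]$. So it multiplies $\theta_x(z)$ by $\la\lambda\ra$.

Next exchange $x_i$ and $x_{i+1}$. Cut by $x_1=\cdots=x_{i-1}=0$ and project to the $(x_i,x_{i+1})$-plane. Then $L_{i-1}$ becomes a point $(\xi,\zeta)$, and $L_i$ becomes a line through it with intercepts $\alpha,\beta$. The exchange replaces the factors $[\xi][\beta]$ by $[\zeta][\alpha]=\epsilon[\alpha][\zeta]$. By \eqref{line},
$$[\xi][\beta]+[\alpha][\zeta]=[\xi][\zeta]+[\alpha][\beta],$$
and each term on the right ignores $L_i$ or $L_{i-1}$. So $\theta_x(z)$ is multiplied by $-\epsilon=\la-1\ra$. We can thus replace any single coordinate. Any two general systems are joined to a sufficiently general third one by such replacements. Hence $\theta$ is well defined, and its equivariance and naturality follow.

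We compute the value on a box by induction, the case $n=1$ being clear. Let $y_i$ be the standard coordinates and let $x$ be general. After a diagonal change of variables, the vector with $x=(0,\ldots,0,1)$ is $(1,\ldots,1)$. The facet $y_i=b_i$, with $b_i\in\{u_i',u_i\}$, then has $h=b_i$. Its projection along $(1,\ldots,1)$ is the box with sides $(u_l'-b_i,u_l-b_i)$ in the coordinates $y_l-y_i$, $l\neq i$. These coordinates, followed by $y_i$, have determinant $(-1)^{n-i}$, and the orientation of the facet contributes $(-1)^{i-1}$. Up to an overall sign, the facet $y_i=u_i$ thus contributes
$$\epsilon^{n-i}\prod_{l\neq i}([u_l-b_i]-[u_l'-b_i])\cdot[b_i]$$
with $b_i=u_i$, and the opposite facet contributes the negative of this expression with $b_i=u_i'$. The factor $\epsilon^{n-i}$ moves $[b_i]$ to the $i$-th place. Expand, and apply Lemma \ref{fractions} at each vertex $(b_1,\ldots,b_n)$.
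\end{proof}

\subsection{The homomorphism}
Sheafify on $X$ the complexes computing the hyperhomology $H_*(E_n(A);\tilde C(\U_n(B)))$, where $\spec B\subset X$ is open. By Proposition \ref{winding}, the result has no homology below degree $n-1$, and $\theta$ gives a morphism from it to $\K_n[n-1]$ in the derived category. We obtain
$$\phi:H_{j-1}(E_n(A);\tilde C(\U))\to H^d(X,\K_n),$$
with $\phi(gz)=\la\det g\ra\phi(z)$ for $g\in GL_n(A)$.

\begin{lem}\label{phibox}
Up to a sign depending only on $d$ and $j$, which we absorb in $\phi$, a standard box with $a$ good satisfies
$$\phi[a\,|\,u_1,\ldots,u_j]=\sum_{x\in V(a)}\delta_x(a)[u_1]\cdots[u_j].$$
\end{lem}

\begin{proof}
Let $\mathcal D_n$ be the sheafified chain complex of the poset of all flats relative to $\U_n$. The former poset has a largest element, so $\mathcal D_n$ is equivalent to the sheafification of $\tilde C(\U_n)[1]$. Products of flats give maps $\mathcal D_n\otimes\mathcal D_{n'}\to\mathcal D_{n+n'}$, and $\mathcal D_1\simeq\tilde\Z[\OO^\times][1]$. The point $a_i$ is a $0$-cycle of $\mathcal D_1$ supported on $V(a_i)$. Its class in $H^1_{V(a_i)}(X,\tilde\Z[\OO^\times])$ is, up to sign, the boundary of $\la a_i\ra-1$.

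The box, with its interior labelled by $\{a\}\times A^j$, is a $j$-cycle of $\mathcal D_n$ supported on $V(a)$. Near $V(a)$ it is the product of the points $a_i$ and the intervals $(1,u_l)$. By Proposition \ref{winding}, $\theta$ sends products of $n$ intervals to the corresponding symbols.
\end{proof}

\subsection{The case $j=1$}
For $v\in Um_{d+1}(A)$, put $cl(v)=\phi(v-e)$, where $e=(0,\ldots,0,1)$ and $v-e$ is taken as a $0$-cycle. The image of $e$ under an elementary generator lies with $e$ in an admissible flat, and so does any row $(a,1)$. Hence $cl$ is constant on elementary orbits, and
\begin{equation}\label{cl}
cl(a,u)=\sum_{x\in V(a)}\delta_x(a)[u]\qquad\text{if $a$ is good.}
\end{equation}
For smooth algebras this is Fasel's map, up to normalization. In the next proof, the use of homotopies extended from the base is modelled on the treatment of vector bundles in \cite{Sch}; see also \cite{Mo,AHW1}.

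\begin{prop}\label{rows}
The map $cl:Um_{d+1}(A)/E_{d+1}(A)\to H^d(X,\K_{d+1})$ is injective.
\end{prop}

\begin{proof}
Put $m=d+1\geq 3$. For a ring $B$, let $\Gamma(B)$ be the simplicial group $E_m(B[\Delta^\bullet])$. Let $\F(B)\subset Um_m(B[\Delta^\bullet])$ be the union of the $\Gamma(B)$-orbits of the constant rows. Then $\pi_0\F(B)=Um_m(B)/E_m(B)$.

\emph{Step 1.} If $sB+tB=B$, then $\F(B)$ is the homotopy fibre product of $\F(B_s)$ and $\F(B_t)$ over $\F(B_{st})$. Indeed, the map $(v,\gamma)\mapsto(v,v\gamma)$ from $\F(B_{st})\times\Gamma(B_{st})$ to $\F(B_{st})^2$ is, on each component, an equivariant map of homogeneous spaces. So it is a Kan fibration. The homotopy fibre product is therefore the homotopy fibre of the projection
$$\{(v,\gamma,v')\in\F(B_s)\times\Gamma(B_{st})\times\F(B_t):v\gamma=v'\}\to\Gamma(B_{st}).$$
This projection is equivariant for $\Gamma(B_s)\times\Gamma(B_t)$. That group is transitive on the target, by Suslin's factorization $E_m(C_{st})=E_m(C_s)E_m(C_t)$, valid for any $B$-algebra $C$ (\cite[Lemma 3.7]{Su}). So the homotopy fibre is the fibre over $1$.

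This fibre is $\F(B)$ by Rao's local-global principle (\cite[Theorem 2.3]{Ra}): a unimodular row of length $\geq 3$ over $C[T]$ is elementarily equivalent to its value at $0$ if this holds locally on $\spec C$. For several variables, apply the principle to $v(TT_1,\ldots,TT_p)$.

A simplicial presheaf with this Mayer--Vietoris property and with contractible value on the empty set agrees on affine open sets with its Zariski fibrant replacement (\cite[Appendix]{Sch}; compare \cite[Theorem 3.3.4]{AHW1}). Hence $[X,\F]_{Zar}=Um_m(A)/E_m(A)$.

\emph{Step 2.} Let $\J\subset\F$ consist of the simplices having a constant unit among their entries. For a local ring $R$ of $X$, the space $\J(R)$ is equivalent to the join of $m$ copies of $R^\times$. It is $(d-1)$-connected, with $\pi_d=\tilde\Z[R^\times]^{\otimes m}$. We claim that $\pi_d\J(R)\to\pi_d\F(R)$ factors through $K_m^{MW}(R)$.

Fix two adjacent places, and add to $\J(R)$ the simplices whose entries in these places form a unimodular pair. This larger subspace of $\F(R)$ is equivalent to the join of the connected space $S=Um_2(R[\Delta^\bullet])$ with $m-2$ copies of $R^\times$. So it suffices to check \eqref{pres} in $H_1(S)$, where a tensor $(\la u\ra-\la u'\ra)\otimes(\la v\ra-\la v'\ra)$ is represented by the boundary of a rectangle. The second relation holds because $\mathrm{diag}(b,b^{-1})\in E_2(R)$ acts trivially on $H_1(S)$.

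For the third relation, let $y$ be a unit. The triangle with vertices $(1,0)$, $(1,y)$, $(x,y)$ bounds the unimodular square $(1+T_1T_2(x-1),T_1y)$. The same holds with the two coordinates exchanged. The rectangle with opposite corners $(1,1)$ and $(t,1-t)$ is obtained from the triangle $(1,0),(1,1),(0,1)$ by removing the triangles $(1,0),(1,1-t),(t,1-t)$ and $(0,1),(t,1),(t,1-t)$. All three bound, which proves the claim.

\emph{Step 3.} Take the Moore--Postnikov factorization $\J\to\J'\to\F$ in which $\J'$ is locally $(d-1)$-connected and the sheaf $\pi_d\J'$ is the image of $\pi_d\J$ in $\pi_d\F$. This sheaf is a quotient of $\K_m$ by Step 2. Since $\dim X=d$, we have $[X,\J']_{Zar}=H^d(X,\pi_d\J')$.

A unimodular row is locally a vertex of $\J$, so it defines an element of this group. For a row $(a,u)$ with $a$ good, that element is the image of \eqref{cl}, up to a fixed sign. This is the computation of Lemma \ref{phibox}, with $\mathcal D_m$ replaced by the chains of the pair $(B[\Delta^\bullet]^m,\J(B))$, which is the $m$-fold product of the pair $(B[\Delta^\bullet],B^\times)$. Every orbit contains such a row, by adding general multiples of the last entry to the others. Rows with the same class $cl$ thus have the same image in $[X,\F]_{Zar}$, and Step 1 concludes.
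\end{proof}

\section{Generators for the relative homology}\label{generators}
From now on $j\geq 2$.

\subsection{Comparison with the poset of flats}
We use the localization method of \cite[\S2]{Sch}. Let $\Sigma\subset\Z[A^\times]$ be the multiplicative set of elements of augmentation $1$ that are supported on $n(n-1)$-th powers, and let $\Lambda=\Sigma^{-1}\Z[A^\times]$. It is proved there that for each $q\geq 1$ some $s\in\Sigma$ acts locally nilpotently on $H_q(N)$ for every $A$-module $N$, the units acting by scalar multiplication.

Let $G_r\subset GL_r(A)$ be the preimage of $A^\times\subset K_1(A)$, and put $G=G_n$. Then $G/E_n(A)=A^\times$. For a complex $C$ of $G$-modules, put
$$h_*(C)=\Sigma^{-1}H_*(E_n(A);C)=H_*(G;\Lambda\otimes C).$$
An element $g\in G$ acts on $h_*(C)$, through its action on $C$ and $E_n(A)$, as $\la\det g\ra$.

\begin{lem}\label{kill}
Let $N$ be an $A$-module and $r\in\Z$.
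\begin{enumerate}[(i)]
\item An additive map $\chi$ from $N$ to a $\Lambda$-module is zero if $\chi(\lambda x)=\la\lambda^r\ra\chi(x)$ for all $\lambda\in A^\times$.
\item Let $N\rtimes Z\subset G$. Suppose that for each $\lambda\in A^\times$ some central element of $Z$ of determinant $\lambda^r$ acts on $N$ by $\lambda$. Then $H_*(Z;\Lambda)=H_*(N\rtimes Z;\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\Sigma$ is stable under $\la\lambda\ra\mapsto\la\lambda^{\pm r}\ra$. This gives (i), using $H_1(N)=N$. For (ii), central elements act trivially on $H_p(Z;\Lambda\otimes H_q(N))$. So the action of $\lambda$ on this group through $N$ is multiplication by $\la\lambda^{\pm r}\ra$. If $q\geq 1$, some $s\in\Sigma$ then acts both invertibly and locally nilpotently, and the group vanishes.
\end{proof}

\begin{prop}\label{compare}
We have $h_{i-1}(\tilde C(\U))=H_i(E_n(A),\tilde E_{n-1}(A))$. This group is zero for $i<j$. For $i=j$ it is generated over $\Lambda$ by prisms in good flats.
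\end{prop}

\begin{proof}
The group $G$ is transitive on $Um_n(A)$, with stabilizer $A^{n-1}\rtimes G_{n-1}$. Lemma \ref{kill} gives $h_{i-1}(\tilde C(Um_n(A)))=\Sigma^{-1}H_i(E_n(A),\tilde E_{n-1}(A))$. Scalar matrices show that $\Sigma$ acts as the identity on the homology of $E_n(A)$ and of $\tilde E_{n-1}(A)$. So it acts invertibly on the relative homology, and the localization can be dropped.

Let $\U'$ be the poset of pairs $(v,L)$ with $v\in L\in\U$, ordered by inclusion for fixed $v$. It retracts onto the discrete set $Um_n(A)$. We show that $C_p(\U')\to C_p(\U)$ is an isomorphism on $h_*$. The fibre over a chain $L_0<\cdots<L_p$ is the set $L_0=v+D$. Choose a complement $D'$ of $D$ containing $v$. The stabilizer of the chain is $\mathrm{Hom}(D',D)\rtimes Z$, where $Z$ also preserves $D'$ and hence fixes $v$. It is transitive on $L_0$, and the stabilizer of $v$ in it is $\mathrm{Hom}(D'/Av,D)\rtimes Z$. The automorphisms $\lambda\oplus 1$ of $D\oplus D'$ are central in $Z$. By Lemma \ref{kill}, both stabilizers have the homology of $Z$, and Shapiro's lemma applies. Thus $Um_n(A)\subset\U$ induces an isomorphism on $h_*$.

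This inclusion factors through $W$, so $\iota$ is onto on $h_*$. The span of a frame of length $\leq j-1$ has corank $\geq d+1$. A general vector $v$ therefore extends any finite set of such frames. Coning with $v$ shows that $\tilde H_p(W)=0$ for $p\leq j-2$, which gives the vanishing. It follows that $h_{j-1}(\tilde C(W))$ is generated by the $(j-1)$-cycles of $W$.

Such a cycle is a sum of boundaries of simplices $(v,\tau)$, where $\tau$ is a frame of length $j$ and all facets are frames. For general $v$, the edges of $(v,\tau)$ at a vertex form a frame, because the direction of $\tau$ has corank $d+1$. The flat spanned by $(v,\tau)$ is good, because the linear span of $\tau$ has corank $d$. So these simplices are prisms in good flats.
\end{proof}

Put $M=h_{j-1}(\tilde C(\U))=H_j(E_n(A),\tilde E_{n-1}(A))$. Classes of prisms are henceforth taken in $M$. Squares act trivially on $\K_n$, so we have a homomorphism $\phi:M\to H^d(X,\K_n)$.

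\subsection{Relations between boxes}

\begin{lem}\label{rel}
\begin{enumerate}[(i)]
\item For fixed $a\in P$, the class of a box is a multilinear function of the elements $\la u_l\ra-\la u_l'\ra$ of $\tilde\Z[(A/(a))^\times]$. In particular it vanishes if the endpoints of one side are congruent modulo $(a)$.
\item Exchanging two sides multiplies the class by $\epsilon=-\la-1\ra\in\Lambda$. For a standard box and $g\in G_d$, replacing $a$ by $ag$ multiplies it by $\la\det g\ra$.
\item (Reciprocity.) Let $a'\in A^{d-1}$, and let $S_l=(b_l',b_l)$, $0\leq l\leq j$, be pairs such that entries of different pairs are comaximal modulo $(a')$. Then
$$\sum_{l=0}^j\epsilon^l\left([a',b_l\,|\,S_0,\ldots,\widehat{S_l},\ldots,S_j]-[a',b_l'\,|\,S_0,\ldots,\widehat{S_l},\ldots,S_j]\right)=0.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $F(u',u)$ be the class as a function of one side. By subdivision, $F(u'',u')+F(u',u)=F(u'',u)$. A shear from $P$ to the axis of that side shows that $F(u'+c,u+c)=F(u',u)$ for $c\in(a)$. Hence $\chi(c)=F(u,u+c)$ is independent of $u$ and additive in $c\in(a)$. Scaling the axis gives $\chi(\lambda c)=\la\lambda\ra\chi(c)$, so $\chi=0$ by Lemma \ref{kill}. This proves (i). Assertion (ii) is the action of $G$. For (iii), apply rule (b) to the $(j+1)$-dimensional box with sides $S_l$ in $\{a'\}\times A^{j+1}$, and permute coordinates.
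\end{proof}

By (ii), the distinguished entry in (iii) may be put in any of the first $d$ places. By (i), the term of an endpoint vanishes if that endpoint is a unit modulo $(a')$.

\subsection{Reduction to standard boxes}

\begin{prop}\label{boxes}
The $\Lambda$-module $M$ is generated by the standard boxes $[a\,|\,u_1,\ldots,u_j]$ with $a$ good.
\end{prop}

\begin{proof}
\emph{Step 1: from prisms to boxes.} Fix a good flat $L=\{a\}\times D\subset P\oplus D$. The type of a prism in $L$ is the pair $(r,q)$, where $q$ is the number of blocks and $r$ is the number of blocks of length one. Order types lexicographically. We show that a prism $Q$ with $r<j$ vanishes modulo the $\Lambda$-submodule generated by the prisms of higher type.

Write $Q=Q'\times Q''$ and $D=D'\oplus D''$, where $Q''$ collects the blocks of length one. A flat $\{a\}\times L'\times D''$ is admissible if and only if $L'$ misses the origin at each of the finitely many points of $Z(L)$.

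We first show that, in the quotient, the class does not change under a translation by $z\in D'$, provided $Q+z$ is a prism. Let $y\in D'$ have distinct coordinates in $\Omega$. Then $Ay$ is a complement in $D'$ to the direction of each facet of $Q'$. Suppose that $Q+cy$ is a prism, and consider the cylinder from $Q$ to $Q+cy$. A face $F\times[0,1]$ is labelled by adding $Ay$ to the label of $F$. This is a labelling as soon as the labels coming from the faces $F=F'\times Q''$, with $F'$ of codimension two, are admissible. That holds if $y$ avoids finitely many hyperplanes over the points of $Z(L)$. A lateral facet of the cylinder which comes from a facet of $Q''$ vanishes by rule (a). The other lateral facets are prisms with more than $r$ blocks of length one. So $Q$ and $Q+cy$ agree in the quotient.

If $\Omega$ is large, all but an arbitrarily small proportion of the vectors with coordinates in $\Omega$ satisfy these conditions on $y$, for both $Q$ and $Q+z$. For each coordinate, two of them then differ in that coordinate alone. So such vectors $y_1,\ldots,y_N$ generate $D'$. Write $z=\sum z_iy_i$. Translate $Q$ successively by the $\gamma_iy_i$, and $Q+z$ successively by the $(\gamma_i-z_i)y_i$. Both paths end at the same prism. All intermediate prisms and cylinders are admissible if finitely many affine functions of $\gamma$ over residue fields are nonzero. Each of them is nonzero at $\gamma=0$ or at $\gamma=(z_i)$, so a general $\gamma$ works. This proves the invariance.

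Now choose a block of $Q'$, of length $m\geq 2$. Let $\chi(c)$ be the class in the quotient of a general $D'$-translate of $Q$, with the size of this block changed to $c\in A$. Cut the simplex of size $c+c'$ along the walls $t_l=c'$, which are admissible for a general translate. The pieces are
$$\{c+c'\geq t_1\geq\cdots\geq t_l\geq c'\}\times\{c'\geq t_{l+1}\geq\cdots\geq t_m\geq 0\},\qquad 0\leq l\leq m,$$
where the inequalities refer to the real model. For $0<l<m$ they give prisms of higher type. So $\chi(c+c')=\chi(c)+\chi(c')$ by rule (c). Scaling the block gives $\chi(\lambda c)=\la\lambda^m\ra\chi(c)$. By Lemma \ref{kill}, $\chi=0$. It follows that boxes in good flats generate $M$.

\emph{Step 2: making the box standard.} Consider a box $Q$ in the good flat $\{a\}\times A^j\subset P\oplus A^j$, with axes $e_1,\ldots,e_j$. After applying an element of $E_n(A)$, we may assume that $e_2,\ldots,e_j$ are the last standard vectors and that $P\oplus Ae_1=A^{d+1}$. Choose a general vector $(p,\beta)\in P\oplus Ae_1$, with unit coordinates in $A^{d+1}$. Then $V(a+p)$ has height $\geq d$ and misses $V(a)$. Moreover the locus $C$ where $a$ and $p$ are linearly dependent has height $\geq d-1$.

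By Lemma \ref{rel}, we may change the endpoints modulo $(a)$. We require each endpoint $u$ to be congruent to $1-\beta$ modulo $(a+p)$. Let $Z_u\subset C$ be the locus where $(a,u)$ is a multiple of $(p,\beta)$. It misses $V(a)\cup V(a+p)$, and any other point belongs to it for at most one residue of $u$. By Lemma \ref{gp}(i), we can choose the $2j$ endpoints in turn so that the $Z_u$ have height $\geq d$ and are pairwise disjoint.

Let $y=(p,\beta,\ldots,\beta)$ and form the cylinder from $Q$ to $Q+y$. The flat of the lateral facet attached to the endpoint $u$ has zero locus $Z_u$. So these flats are good, and the labels of the intersections of lateral facets are admissible. The box $Q+y$ has class zero, since all its endpoints are $1$ modulo $(a+p)$. Hence $Q$ is a signed sum of boxes in good flats, with axes $y$ and $e_i$, $i\neq l$, for some $l$.

The exchange of $e_1$ and $e_l$ lies in $G$ and fixes $y$, so we may take $l=1$. The frame $(y,e_2,\ldots,e_j)$ is carried to the standard one by an element of $G$, because $(p,\beta)$ has a unit coordinate. Multilinearity finally reduces to sides of the form $(1,u)$.
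\end{proof}

\section{The inverse homomorphism}\label{inverse}
All boxes are now standard, and we write $u$ for $(u_1,\ldots,u_j)$ when convenient.

\subsection{Localization of boxes}
As in the theory of Euler class groups (\cite{BS}), consider an ideal $\q$ with $V(\q)$ of height $\geq d$, together with $d$ generators $\bar a$ of $\q/\q^2$. Let $\bar u$ be a family of $j$ units of $A/\q$. A general lift $a$ of $\bar a$ is good, and $(a)=\q\rr$ for a \emph{residual} ideal $\rr$ comaximal with $\q$. Choose lifts $u_l$ of the $\bar u_l$ that are $1$ modulo $\rr$.

\begin{lem}\label{local}
The class $\sigma(\q,\bar a,\bar u)=[a\,|\,u]$ does not depend on the good lift $a$ or on $u$.
\end{lem}

\begin{proof}
Independence of $u$ follows from Lemma \ref{rel}. We first prove
\begin{equation}\label{drop}
[a'',x,bc\,|\,u]=[a'',x,b\,|\,u]
\end{equation}
whenever $a''\in A^{d-2}$, $c=1-zb$, and the $u_l$ are units modulo $(a'',x,b)$ and are $1$ modulo $(a'',x,c)$. Changing the $u_l$ in turn modulo $(a'',x,bc)$, we may assume $u_l\equiv 1$ modulo $cu_1\cdots u_{l-1}$. Put $y=1-x$ and $x'=1-yc$. Then $x'-x\in(b)\subset(bc,u_l)$. Apply reciprocity over $(a'',bc)$ to the pairs $(x,x')$ and $(1,u_l)$. Only the terms of the first pair survive, so we may replace $x$ by $x'$ on the left of \eqref{drop}. We may do so on the right by an elementary operation. Now
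$$\begin{pmatrix}bc\\ x'\end{pmatrix}=\begin{pmatrix}c+zbx'&-zb^2\\-zyx'&1+zyb\end{pmatrix}\begin{pmatrix}b\\ x'\end{pmatrix}.$$
This matrix has determinant $1$. Its class in $SK_1(A)$ is given by the Mennicke symbol of its second column. That symbol is trivial by multiplicativity, since $1+zyb$ is $1$ modulo $z$ and modulo $b$. Lemma \ref{rel}(ii) gives \eqref{drop}.

Next let $(a',b)$ and $(a',\tilde b)$ be lifts of $\bar a$ with comaximal residual ideals $\rr$ and $\tilde\rr$. Modulo $(a')$ we have $b-\tilde b\in\q^2=(b^2,\tilde b^2)$. So $bc\equiv\tilde b\tilde c$ modulo $(a')$ for some $c\in 1+(b)$ and $\tilde c\in 1+(\tilde b)$. Take $u_l\equiv 1$ modulo $c\tilde c\,\rr\tilde\rr$. By \eqref{drop}, both lifts give the same class.

Finally, let $a$ be any good lift. Add to each entry multiples of the preceding ones, with general coefficients in $\q$. This changes neither $\bar a$ nor the class, and it makes $V(a_{i+1},\ldots,a_d)\setminus V(\q)$ of height $\geq d-i$ for all $i$. For a general lift $a^*$, the rows $(a_1^*,\ldots,a_i^*,a_{i+1},\ldots,a_d)$ are then good. Consecutive ones have comaximal residual ideals, since their common zeros outside $V(\q)$ have height $\geq d+1$. So $a$ and $a^*$ give the same class. The same $a^*$ can be used for two given lifts.
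\end{proof}

For $x\in X$ of height $d$, a system of parameters $a$ of $\OO_x$ and units $u_l\in\OO_x^\times$, we thus get an element $\sigma_x(a;u_1,\ldots,u_j)\in M$.

\begin{lem}\label{add}
If $a$ is good, then $[a\,|\,u]=\sum_{x\in V(a)}\sigma_x(a;u)$.
\end{lem}

\begin{proof}
It suffices to show that $\sigma(\q,\bar a,\bar u)$ is additive for a comaximal decomposition $\q=\q_1\q_2$. Choose $t$ congruent to $\bar a_1$ modulo $\q_1^2$ and to $1-\bar a_1$ modulo $\q_2^2$. For general choices we get a good lift $a=(a',b)$ whose first entry is $t(1-t)$. Since $d\geq 2$, this entry belongs to $a'$. Hence $A/(a')=B_1\times B_2$ with $V(\q_i)\subset\spec{B_i}$.

Say that a side has type $1$ if its endpoints agree in $B_2/b$, and type $2$ if they agree in $B_1/b$. We claim that a box over $a$ vanishes if its first side has type $1$ and its second side has type $2$. We are free to lift the endpoints from $B_i/b$ to $B_i$. In $B_1$, lift the sides in the order $2,3,\ldots,j,1$, giving side $2$ equal endpoints. In $B_2$, use the order $1,3,\ldots,j,2$, giving side $1$ equal endpoints. In both cases, make each endpoint congruent to $1$ modulo the endpoints of all earlier sides, which are comaximal with $b$.

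In $A/(a')$, the endpoints of side $2$ now agree modulo each endpoint of side $1$. The endpoints of side $1$ agree modulo each endpoint of any other side. Reciprocity over $a'$, with $S_0=(1,b)$, proves the claim.

Let $N_i\subset\tilde\Z[(A/(a))^\times]$ be generated by the sides of type $i$. By the claim and symmetry, the class of a box vanishes when one argument is in $N_1$ and another is in $N_2$. Write $u_l=u_l^{(1)}u_l^{(2)}$ modulo $(a)$, where $(1,u_l^{(i)})$ has type $i$, and put $\nu_i=\la u_l^{(i)}\ra-1$. Then $\la u_l\ra-1=\nu_1+\nu_2+\nu_1\nu_2$, with $\nu_1\nu_2\in N_1\cap N_2$. Since $j\geq 2$, expanding gives $[a\,|\,u]=[a\,|\,u^{(1)}]+[a\,|\,u^{(2)}]$, as required.
\end{proof}

\subsection{Relative unimodular rows}
For $s\in A$, let $A(s)=A\times_{A/s^2}A$ and $Y_s=\spec{A(s)}$. This ring is noetherian of dimension $d$ and has many units. We regard $X_s$ as an open subset of $Y_s$ through the first copy of $X$. Let $H_s\subset H^d(Y_s,\K_{d+1})$ be the subgroup generated by the local symbols at points of $X_s$.

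\begin{prop}\label{key}
For $w=(w_2,\ldots,w_j)$ with $w_l\in A_s^\times$, there is a homomorphism $\psi_{s,w}:H_s\to M$ sending $\delta_x(a)[u]$ to $\sigma_x(a;u,w)$ for all $x\in X_s$.
\end{prop}

\begin{proof}
Let $v=(a,u)\in Um_{d+1}(A)$ satisfy $a_1\equiv 1$ modulo $s$. The $w_l$ define units modulo $a_1$, so $f(v)=[a\,|\,u,w]$ is defined. By Lemma \ref{rel}, $f$ is unchanged when we add a multiple of some $a_i$ to another entry, as long as the congruence on $a_1$ is kept.

It is also unchanged when we add $\lambda u$ to $a_i$ with $i\geq 2$. Indeed, apply reciprocity over the remaining entries of $a$ to the pairs $(a_i,a_i+\lambda u)$, $(1,u)$ and $(1,w_l)$. These entries include $a_1$, so the terms of the $w_l$ vanish. The term of $u$ vanishes by Lemma \ref{rel}(i). Adding $s\lambda u$ to $a_1$ is a commutator of operations already treated, through the entry $a_2$. Thus $f$ is invariant under the group generated by the elementary matrices with parameters in $sA$. This group contains the relative elementary group $E_{d+1}(A,s^2A)$ (\cite{Ti}).

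Let $e=(1,0,\ldots,0)$. A unimodular row $v\equiv e$ modulo $s^2$ gives a unimodular row $(v,e)$ over $A(s)$. Let $S\subset H^d(Y_s,\K_{d+1})\times M$ be the set of the pairs $(cl(v,e),f(v))$. If $a$ is good, then \eqref{cl} and Lemma \ref{add} show that this pair is
\begin{equation}\label{pair}
\sum_x\bigl(\delta_x(a_x)[u_x],\ \sigma_x(a_x;u_x,w)\bigr),
\end{equation}
where $x$ runs through $V(a)\subset X_s$ and $(a_x,u_x)=(a,u)$.

Conversely, every sum \eqref{pair} over distinct points of $X_s$ lies in $S$. Take $a$ general among the rows congruent to $a_x$ modulo $(a_x)^2$ at each $x$ and to $(1,0,\ldots,0)$ modulo $s^2$. Then take $u$ congruent to $u_x$ at each $x$, to $1$ modulo the residual ideal, and to $0$ modulo $s^2$.

By adding general multiples of $s^2u$ to the $a_i$, we can write any element of $S$ in the form \eqref{pair} with points outside a given finite set. So $S$ is closed under addition. Its first projection is the group $H_s$, because $-\delta_x(a)[u]=\delta_x(ua_1,a_2,\ldots,a_d)[u^{-1}]$.

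Suppose that $cl(v,e)=0$. By Proposition \ref{rows} for $A(s)$, we have $(v,e)=(eg_1,eg_2)$ with $(g_1,g_2)\in E_{d+1}(A(s))$. Then $v=eg_2^{-1}g_1$ and $g_2^{-1}g_1\in E_{d+1}(A,s^2A)$. Hence $f(v)=f(e)=0$. If now $(h,\mu)$ and $(-h,\mu')$ lie in $S$, their sum shows that $\mu=-\mu'$. So $\mu$ is determined by $h$, and $S$ is the graph of a homomorphism.
\end{proof}

\begin{rem}
For $s=1$, this proof and Corollary \ref{gen} show that the map of Proposition \ref{rows} is also surjective.
\end{rem}

\begin{cor}\label{relations}
For fixed $x$ and $a$, the elements $\sigma_x(a;u_1,\ldots,u_j)$ satisfy the relations \eqref{pres}.
\end{cor}

\begin{proof}
Regard $\sigma_x(a;-)$ as a multilinear function of formal symbols $[u_l]$. The first relation is clear. By Proposition \ref{key} and Lemma \ref{delta}, replacing $[u_1]$ by $\la b\ra[u_1]=[bu_1]-[b]$ has the same effect as replacing $a_1$ by $ba_1$. It has no effect if $b$ is a square. By symmetry the same holds in every place, which gives the second relation.

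Fix $w_3,\ldots,w_j\in A$ invertible at $x$, and put $\kappa(t)=\sigma_x(a;t,1-t,w_3,\ldots,w_j)$. Choose a good lift of $a$ with $a_1\equiv 1$ modulo $w_3\cdots w_j$. Let $t\in A$ be such that $t(1-t)$ is a unit modulo $(a)$. Reciprocity for the pairs $(1,a_d)$, $(1,t)$, $(1,1-t)$ and $(1,w_l)$ gives $[a\,|\,t,1-t,w_3,\ldots,w_j]=0$. We can change $t$ at $x$ without changing it at the other points of $V(a)$. By Lemma \ref{add}, $\kappa(t)=\kappa$ is therefore independent of $t$. The same holds for the element $\kappa_b$ obtained by replacing $a_1$ by $ba_1$.

Take $t=r^2$, with $r$ and $1\pm r$ units. The identity $(\la b\ra-1)[r^2]=(\la r^2\ra-1)[b]$ in the augmentation ideal gives $\kappa_b=\kappa$ for all $b$. Exchanging the two places gives $\kappa=-\kappa_{-1}=-\kappa$. Finally, expand $[r^2][1-r^2]$ by means of
$$[1-r^2]=[1-r]+\la 1-r\ra[1+r],\qquad [r^2]=(1+\la r\ra)[r]=(1+\la-r\ra)[-r].$$
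This gives $\kappa=4\kappa$. Hence $\kappa=0$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $A$ be a noetherian ring with many units, of dimension $d\geq 2$. Let $j\geq 2$ and $n=d+j$. Then $\phi$ induces isomorphisms
$$H_j(E_n(A),\tilde E_{n-1}(A))\simeq H_j(SL_n(A),SL_{n-1}(A))\simeq H^d(X,\K_n^{MW}).$$
\end{thm}

\begin{proof}
Let $\mathcal P=\bigoplus_{(s,w)}(\K_{d+1})_{X_s}$, the sum being over the pairs in Proposition \ref{key}. Multiplication by $[w_2]\cdots[w_j]$ gives an epimorphism $\mathcal P\to\K_n$. The sheaf $(\K_{d+1})_{X_s}$ has the same cohomology on $X$ and on $Y_s$. By Proposition \ref{approx} and right exactness, its $H^d$ maps into $H_s$. So the $\psi_{s,w}$ define a homomorphism $\Psi:H^d(X,\mathcal P)\to M$. We show that it factors through $H^d(X,\K_n)$.

Each relation \eqref{pres} in degree $n$ involves only the first $d+1$ places or only the last $j$ places. The kernel of $\mathcal P\to\K_n$ is therefore generated by the images of maps
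$$(\K_d)_U\to\mathcal P,\qquad \alpha\mapsto\sum_\nu n_\nu\,(\alpha[u_\nu])_{(s_\nu,w_\nu)}.$$
Here $U\subset\bigcap X_{s_\nu}$, $u_\nu\in\OO(U)^\times$, and the formal sum $\sum n_\nu(u_\nu,w_\nu)$ of $j$-tuples of units on $U$ is zero or one of the relations \eqref{pres}.

Let $\xi\in H^d(X,(\K_d)_U)$ and $s=\prod s_\nu$. Proposition \ref{approx} on $Y_s$ gives a single combination $\xi'=\sum_im_i\delta_{x_i}(a_i)$, with $x_i\in U$, such that $\xi[u_\nu]=\xi'[u_\nu]$ in $H^d(Y_s,\K_{d+1})$ for every $\nu$. The map $Y_{s_\nu}\to Y_s$ is an isomorphism over $U$, so the same equality holds on $Y_{s_\nu}$. Hence $\Psi$ sends the image of $\xi$ to
$$\sum_im_i\sum_\nu n_\nu\,\sigma_{x_i}(a_i;u_\nu,w_\nu),$$
which is zero by Corollary \ref{relations}. By right exactness, we get a homomorphism
$$\psi:H^d(X,\K_n)\to M,\qquad \delta_x(a)[u_1]\cdots[u_j]\mapsto\sigma_x(a;u_1,\ldots,u_j).$$

By Lemmas \ref{phibox} and \ref{delta}, $\phi\psi$ fixes the local symbols. So $\phi\psi=\mathrm{Id}$ by Corollary \ref{gen}. The map $\psi$ is $A^\times$-equivariant and $\Sigma$ acts as the identity on its source, so its image is a $\Lambda$-submodule. It is onto by Proposition \ref{boxes} and Lemma \ref{add}. Thus $\phi:M\to H^d(X,\K_n)$ is an isomorphism.

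Both $SL_n(A)/E_n(A)$ and $SL_{n-1}(A)/\tilde E_{n-1}(A)$ equal $SK_1(A)$. The Hochschild--Serre spectral sequence and the vanishing in Proposition \ref{compare} identify $H_j(SL_n(A),SL_{n-1}(A))$ with the coinvariants of $SK_1(A)$ on $M$. This action is trivial, because $\phi$ is injective and $SL_n(A)$-invariant.
\end{proof}

\begin{rem}
The same spectral sequence identifies $H_j(GL_n(A),GL_{n-1}(A))$ with the coinvariants of $A^\times$ on $H^d(X,\K_n^{MW})$.
\end{rem}

\section{Applications and examples}\label{examples}

\subsection{Unstable $K$-groups}
Recall that $K_i(r,A)=\pi_iBGL_r(A)^+$, where the plus construction kills $E_r(A)$ and $r\geq 3$.

\begin{thm}\label{unstable}
Let $A$ be a noetherian ring with many units, of dimension $d\geq 2$. For $j\geq 3$ and $n=d+j$, there is an exact sequence
$$K_j(n-1,A)\to K_j(n,A)\to H^d(X,\K_n^{MW})\to K_{j-1}(n-1,A)\to K_{j-1}(A)\to 0.$$
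\end{thm}

\begin{proof}
Here $\tilde E_{n-1}(A)=E_{n-1}(A)$, and $BE_r(A)^+$ is the universal cover of $BGL_r(A)^+$. By Proposition \ref{compare} and the relative Hurewicz theorem, the pair $(BE_n(A)^+,BE_{n-1}(A)^+)$ is $(j-1)$-connected and its $\pi_j$ is $M$. The same connectivity in larger ranks gives $K_{j-1}(n,A)=K_{j-1}(A)$. Now apply Theorem \ref{main}.
\end{proof}

For $j=2$, the homology sequence of the pair reads
$$H_2(SL_{d+2}(A))\to H^d(X,\K^{MW}_{d+2})\to H_1(SL_{d+1}(A))\to SK_1(A)\to 0.$$

\subsection{Smooth algebras}
Let $X$ be smooth over a perfect field. The map from $\K_n$ to Morel's unramified sheaf is bijective at the generic points and onto at the points of height one (\cite[Theorem 3.22]{Mo}). Its kernel and cokernel are thus supported in dimensions $\leq d-1$ and $\leq d-2$, and it induces an isomorphism on $H^d$. In characteristic not $2$, our group is therefore the group $H^d(A,G^{d+j})$ of \cite{Fa}. In any characteristic, the Gersten complex presents it as a quotient of the sum of the groups $K_j^{MW}(k(x))$ over the closed points.

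\begin{cor}
Let $A$ be a smooth $k$-algebra of dimension $d\geq 2$, and let $j\geq 2$.
\begin{enumerate}[(i)]
\item If $k$ is an infinite algebraic extension of $\mathbb F_p$, then $H_j(SL_{d+j}(A),SL_{d+j-1}(A))=0$.
\item If $k=\R$, and $X$ is rational with trivial canonical bundle, then this group is free abelian on the compact connected components of $X(\R)$.
\end{enumerate}
\end{cor}

\begin{proof}
For $j\geq 2$, the group $K_j^{MW}$ of an algebraic extension of $\mathbb F_p$ is zero. This gives (i). For (ii), the group $H^d(A,G^{d+j})$ is computed in \cite[Theorem 5.7]{Fa}.
\end{proof}

For the real algebraic sphere of dimension $d$ the group is $\Z$. So the vanishing range $i<n-d$ is sharp whenever $d\geq 2$ and $n\geq d+2$.

\subsection{The hypotheses}
Theorem \ref{main} is false for $d=1$. Let $A$ be the ring of an elliptic curve over $k=\overline{\mathbb F}_p$ with one point removed. By Knudson's computation (\cite{Kn}), the group $H_1(GL_2(A)/k^\times)$ has direct summands $k^\times$. Since $SL_2(A)$ maps onto $GL_2(A)/k^\times$, we get $H_1(SL_2(A))\neq 0$. On the other hand, $H_1(SL_3(A))=SK_1(A)=0$ by \cite{BMS}. Hence $H_2(SL_3(A),SL_2(A))\neq 0$, whereas $H^1(X,\K_3^{MW})=0$ because $K_2^{MW}(k)=0$.

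It is also false without many units. Let $A=\mathbb F_2[x,y]$ and $j=3$. The Schur multipliers of $SL_4(\mathbb F_2)$ and $SL_5(\mathbb F_2)$ are $\Z/2$ and $0$. So $H_3(SL_5(\mathbb F_2),SL_4(\mathbb F_2))$ is nonzero, and it is a direct summand of $H_3(SL_5(A),SL_4(A))$. But $H^2(\A^2,\K_5^{MW})=0$ by homotopy invariance.

\end{document}
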